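# Harmonic measure and heat kernels of arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants in the exponent, the harmonic measure of the outer boundary of a ball from which an arbitrary closed set has been removed. The exponent is the sum of a Wiener integral and a geodesic distance, both defined by capacity. The result holds for equations of $p$-Laplace type with any locally bounded non-negative potential. Its companion is a two-sided bound of Aronson type for the Dirichlet heat kernel of every open set. We deduce two-sided bounds for Green's function and a necessary and sufficient condition for Hölder regularity of a boundary point.

## 1 Introduction

Let $d\ge2$ and $1<p\le d$. Let $E\subset\mathbb R^d$ be closed, put $\Omega=\mathbb R^d\setminus E$, and let $V\ge0$ be locally bounded on $\mathbb R^d$. The model case is $p=2$, $V=0$.

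A continuous $W^{1,p}$ function $\phi$ with values in $[0,1]$ is *admissible* for $(x,r)$ if it has compact support in $B(x,2r)$ and equals $1$ near $E\cap\overline{B(x,r)}$. Put
$$
\kappa(x,r)=r^{p-d}\inf_{\phi\ \text{admissible}}\Big(\int|\nabla\phi|^p+\int_{B(x,r)}V(1-\phi)^p\Big).
$$
For $V=0$ this is the relative capacity of $E$ in the ball. Given a small $\delta>0$, define the *capacitary radius* and the *Wiener integral*
$$
\rho(x)=\inf\{r>0:\kappa(x,r)\ge\delta\}\in[0,\infty],\qquad W(x,r)=\int_0^r\kappa(x,s)^{\frac1{p-1}}\frac{ds}s .
$$
Finally, taking the infimum over rectifiable curves from $x$ to $y$, let
$$
\ell(x,y)=\inf_\gamma\int_\gamma\frac{ds}{\rho},\qquad D(x,R)=W(x,R)+\ell\big(x,\partial B(x,R)\big).
$$

We study the harmonic measure of the outer boundary of $B(x,R)\setminus E$, or equivalently the growth forced on a subharmonic function that vanishes on $E$. Motivated by [BGLS], Glücksam [G1] treated this problem for colander sets, where the capacity of $E$ is bounded from below in every ball of a prescribed radius. She found the order of the logarithm of the largest harmonic measure in that class. We show that for each individual set $E$, with no assumption on it, the exponent is of order $D(x,R)$.

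Both terms of $D$ have a long history. Maz'ya [M1] proved the upper bound $e^{-cW}$; see also [GZ], and [DM] for potentials. Divergence of the Wiener integral characterizes regular points [LSW, KM], but the integral does not determine the rate of decay. When $E$ is uniformly fat, $\ell$ is comparable to the quasihyperbolic distance, and two-sided bounds follow from Harnack chains and Ancona's strong barriers [An]. Aikawa [Ai] allowed exceptional sets of small capacity in Harnack chains. Capacitary radii appear in [MS, M2].

For Schrödinger operators, distances of this kind go back to Agmon [Ag], and the corresponding action appears in [LY]. Shen [S] and Mayboroda and Poggi [MP] proved two-sided bounds for potentials in a reverse Hölder class. Precise bounds for Dirichlet heat kernels are known under geometric hypotheses such as inner uniformity [GS]. We know of no earlier matching bounds for arbitrary sets or potentials. The difficulty of constructing extremal examples for nonlinear equations was pointed out in [G2].

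### 1.1 Results

Consider the equation
$$
-\operatorname{div}\mathcal A(x,\nabla u)+Vu^{p-1}=0. \tag{1}
$$
As in [HKM], $\mathcal A$ is a strictly monotone Carathéodory field with
$$
\mathcal A(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad|\mathcal A(x,\xi)|\le\Lambda|\xi|^{p-1},\qquad\mathcal A(x,t\xi)=t|t|^{p-2}\mathcal A(x,\xi).
$$
Subsolutions and supersolutions are weak, continuous and non-negative. For $x\in\Omega$ let
$$
\omega(x,R)=\sup\{u(x):\ u\le1\text{ is a subsolution in }B(x,R),\ u=0\text{ on }E\}.
$$
For the Laplace equation this is the harmonic measure of the outer boundary of $B(x,R)\setminus E$.

In all the statements, $0<\delta\le\delta_0(d,p,\Lambda)$. The positive constants $c,C$ depend only on $d,p,\Lambda,\delta$, and **not on $E$ or $V$**.

**Theorem 1.1.** *Let $x\in\Omega$ and $R>0$.*

*(A) For $0<\theta\le1$,* $\quad\omega(x,(1+\theta)R)\le C\theta^{-C}e^{-cD(x,R)}$.

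*(B)* $\quad\omega(x,R)\ge c\,e^{-CD(x,R)}$.

In Phragmén–Lindelöf terms, a subsolution vanishing on $E$ satisfies $\sup_{B(x,2R)}u\ge c\,u(x)e^{cD(x,R)}$, and some subsolution in $B(x,R)$ grows by a factor of at most $Ce^{CD(x,R)}$.

**Remark.** Both terms are needed. If $E=\emptyset$ and $V=1$, then $W$ is of order $\log R$ and $\ell$ is of order $R$. If $E$ is a disc in the plane and $V=0$, then $W$ is of order $\log\log R$ and $\ell$ is bounded. The margin $\theta$ is needed too. A fine half-open screen just inside the sphere makes $\ell$ large, while $\omega(x,R)$ stays bounded from below.

Now let $p=2$ and $\mathcal A(x,\xi)=A(x)\xi$ with $A$ symmetric. Let $k_t(x,y)$ be the Dirichlet heat kernel of $-\operatorname{div}A\nabla+V$ in $\Omega$. Define
$$
S(t,x,y)=\inf\Big\{\int_0^t\big(|\dot\gamma|^2+\rho(\gamma)^{-2}\big):\ \gamma(0)=x,\ \gamma(t)=y\Big\},
$$
where the curves are absolutely continuous.

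**Theorem 1.2.** *For $x,y\in\Omega$ and $t>0$, put $Q=W(x,\sqrt t)+W(y,\sqrt t)+S(t,x,y)$. Then*
$$
c\,t^{-d/2}e^{-CQ}\le k_t(x,y)\le C\,t^{-d/2}e^{-cQ}.
$$

For $E=\emptyset$ and $V=0$ we have $Q=|x-y|^2/t$, and this is Aronson's estimate [Ar].

**Corollary 1.3.** *Let $d\ge3$ and $G=\int_0^\infty k_t\,dt$. For distinct $x,y\in\Omega$, put $R=|x-y|$ and $Q=W(x,R)+W(y,R)+\ell(x,y)$. Then*
$$
c\,R^{2-d}e^{-CQ}\le G(x,y)\le C\,R^{2-d}e^{-cQ}.
$$

We return to general $p$. Let $\Omega$ be bounded, $V=0$ and $0\in\partial\Omega$. Let $H$ solve (1) in $\Omega$ with boundary values $|z|$. The point $0$ is *Hölder regular* if $H(x)=O(|x|^\alpha)$ for some $\alpha>0$. Logarithmic growth of the Wiener integral is sufficient for this, but not necessary [M3]. For the Laplacian in the plane, Carleson and Totik [CT] obtained a Wiener type criterion under a cone condition.

**Corollary 1.4.** *The point $0$ is Hölder regular if and only if there is $\epsilon\in(0,1)$ such that*
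$$
D(x,|x|^\epsilon)\ge\epsilon\log\frac1{|x|}\qquad\text{for all }x\in\Omega\text{ near }0.
$$
*In particular, for a given $p$, Hölder regularity does not depend on the operator $\mathcal A$.*

### 1.2 An overview of the paper

#### 1.2.1 The upper bound: Section 2

The radius $\rho$ is discontinuous, and a ball in which $E$ has tiny capacity may contain labyrinths of enormous $\ell$-length. We therefore do not multiply estimates over layers. Instead we look at a point where $u\,e^{\alpha h+\beta\ell}$ is almost maximal. Here $h$ counts the scales at which $E$ is large, and $e^{-\alpha h}$ plays the role of Ancona's barrier. Near such a point, a component of a superlevel set of $u$ has bounded $\ell$-diameter, and this contradicts Maz'ya's estimate.

#### 1.2.2 The lower bound: Section 3

We replace a curve by a chain of balls in which $E$ has small capacity. The chain jumps over small clusters of $E$, and it crosses many scales around $x$ in a single link. A Harnack inequality with exceptional sets, in the spirit of [Ai], then loses a fixed factor at each link.

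Section 4 proves Theorem 1.2 with the same tools, and Section 5 proves the corollaries.

## 2 An upper bound

### 2.1 Notation and preliminaries

In the next three facts the constants depend only on $d$ and $p$.

**(K1)** $\kappa\le C$, and $\kappa(x,r)\le C(s/r)^d\kappa(y,s)$ whenever $B(x,r)\subset B(y,s)$. In particular, $W(x,s)\le W(x,r)+C\log(s/r)$ for $s\ge r$.

For the second inequality, multiply an admissible function by a cutoff and use Friedrichs' inequality.

**(K2)** Let $f$ be a continuous $W^{1,p}$ function with values in $[0,1]$ that equals $1$ near $E\cap\overline{B(x,r)}$. If its mean $\bar f$ over $B(x,2r)$ is at most $\frac12$, then
$$
\kappa(x,r)\le Cr^{p-d}\int_{B(x,2r)}\big(|\nabla f|^p+V(1-f)^p\big).
$$

To see this, multiply $(f-\bar f)_+/(1-\bar f)$ by a cutoff and use Poincaré's inequality.

**(K3)** If $E\cap B(x,r)$ contains a ball of radius $r/4$, or if $V\ge r^{-p}$ on $B(x,r)$, then $\kappa(x,r)\ge c$.

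This follows from Friedrichs' inequality. We take $\delta_0\le\min(c,1)$.

A function admissible for $(x,r)$ is admissible for all nearby pairs, so $\kappa$ is upper semicontinuous and $\rho$ is Borel. Also $\kappa(x,r)=O(r^p)$ as $r\to0$, locally uniformly in $\Omega$. Hence $\rho$ is positive and lower semicontinuous on $\Omega$, and there $\kappa(x,\rho(x))\ge\delta$ whenever $\rho(x)<\infty$. Moreover, $\ell(z,z')\to0$ as $z'\to z\in\Omega$.

If $u$ is a subsolution, so is $(u-t)_+$ for $t\ge0$. A continuous $u\ge0$ that is a subsolution in $\{u>0\}$ is a subsolution. We also need Maz'ya's estimate, which is proved with the potential included in the appendix.

**Proposition 2.1.** *If $v\le1$ is a subsolution in $B(z,4r)$ vanishing on $E$, then $v\le1-c\,\kappa(z,r)^{1/(p-1)}$ in $B(z,r)$. Consequently, every subsolution $v$ in $B(z,r)$ vanishing on $E$ satisfies*
$$
v(z)\le Ce^{-c_0W(z,r)}\sup_{B(z,r)}v. \tag{2}
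$$

Define $\sigma$ in the same way as $\rho$, but with the threshold $\delta'=c_*\delta$. The small constant $c_*=c_*(d,p)$ is fixed by the next lemma.

**Lemma 2.2.** *Suppose that $\sigma(z),\sigma(z')\ge r$ and $|z-z'|\le r/100$. Then $z$ and $z'$ are joined by a curve of length at most $Cr$ on which $\rho\ge r/4$.*

*Proof.* For $s\le r/2$ let $F_s=\{y\in B(z,s/4):\rho(y)<r/4\}$. We first cover $F_s$ by balls whose radii satisfy
$$
\sum r_i^{d-1}\le Cc_*s^{d-1}. \tag{3}
$$
We use a standard telescoping argument. Choose $\phi$ admissible for $(z,s)$ such that the measure
$$
\nu=\big(|\nabla\phi|^p+V(1-\phi)^p\mathbf 1_{B(z,s)}\big)dx
$$
has mass less than $\delta's^{d-p}$.

Let $y\in F_s$, and take $t<r/4$ with $\kappa(y,t)\ge\delta$. If $t\ge s/8$, then $B(y,t)\subset B(z,3t)$, and (K1) gives $\kappa(y,t)\le C\delta'<\delta$. So $t<s/8$.

Let $\eta$ be a small multiple of $\delta$, and suppose that $\nu(B(y,a))\le\eta a^{d-1}s^{1-p}$ for all $a\le s$. By Poincaré's inequality, the means of $\phi$ over $B(y,a)$ and $B(y,a/2)$ differ by at most $C\eta^{1/p}(a/s)^{1-1/p}$. For $s/2\le a\le s$, the mean over $B(y,a)$ is at most $C(\delta')^{1/p}$. Summing, the mean over $B(y,2t)$ is at most $\frac12$. Then (K2) gives $\kappa(y,t)\le C\eta<\delta$, a contradiction.

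Thus each $y\in F_s$ is the centre of a ball of some radius $a$ with $\nu$-measure greater than $\eta a^{d-1}s^{1-p}$. Vitali's lemma yields (3).

Now put $s_k=2^{-k-1}r$ and $B_k=B(z,s_k/4)$ for $k\ge0$. The segment between two independent uniform points of $B_k$ meets a given ball of radius $a$ with probability at most $C(a/s_k)^{d-1}$. Call $y\in B_k$ *$k$-good* if $[y,y']$ misses $F_{s_k}$ for more than half of the points $y'\in B_k$. By (3), the other points fill a portion at most $Cc_*$ of $B_k$. Any two $k$-good points are joined by two segments in $B_k\setminus F_{s_k}$.

For small $c_*$, each $B_{k+1}$ contains a point that is both $k$-good and $(k+1)$-good. Hence every $0$-good point is joined to $z$ by a curve of the required kind. Finally, some point is $0$-good for both $z$ and $z'$. $\square$

**Observation 2.3.** *A subset of $\{\sigma\ge r\}$ of Euclidean diameter at most $Nr$ is covered by $C(N)$ sets of $\ell$-diameter at most $C$. If it is a connected subset of $\Omega$, its $\ell$-diameter is at most $C(N)$.*

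The first assertion follows from the lemma. For the second, the values of $\ell(z,\cdot)$ on the set form an interval, which is covered by $C(N)$ intervals of bounded length.

### 2.2 The proof

The main step is the following proposition.

**Proposition 2.4.** *Let $G$ be open, and suppose that $\kappa(z,r)\ge\delta$ for all $z\in G$ and $r\ge R_0$. Let $u\in C(\overline G)$ be a subsolution in $G$ that vanishes on $E\cap\overline G$. Suppose that $u(z)\le e^{-aW(z,R_0)}$ in $G\cap\Omega$, where $a>0$. Then*
$$
u(z)\le Ce^{-\beta\,\ell(z,\Omega\setminus G)},\qquad z\in G\cap\Omega,
$$
*where $C$ and $\beta>0$ depend also on $a$.*

#### 2.2.1 Counting scales

Let $m$ be a large integer, and put $t_j=2^{m-j}R_0$ for $j\ge0$. Let $H_j$ be the set of $y$ such that $\kappa(y,s)\ge\delta'$ for some $s\in(t_j/2,t_j]$. Define
$$
\psi_j(z)=\Big(1-\frac{\operatorname{dist}(z,H_j)}{20t_j}\Big)_+,\qquad h_t=\sum_{t_j\le t}\psi_j,\qquad h=\sum_{j\ge0}\psi_j .
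$$
If $\psi_j(z)>0$, then (K1) gives $\kappa(z,s)\ge c$ for $21t_j\le s\le42t_j$. Therefore
$$
h_t(z)\le C_1W(z,t)+C_1, \tag{4}
$$
with $C_1$ independent of $m$.

Put $\alpha=\min(a,c_0/2)/C_1$ and $M=6e^{\alpha(m+2)}$. By (2) and (4), a subsolution $v\le M$ in $B(z,t)$ that vanishes on $E$ satisfies $v(z)\le CMe^{-2\alpha h_t(z)}$. Fix $m$ so large that every such $v$ satisfies
$$
v(z)<\tfrac12\qquad\text{whenever }h_t(z)\ge m. \tag{5}
$$
On $G\cap\Omega$ we have $h\ge m+1$, since $G\subset H_j$ for $j\le m$. We also have $ue^{\alpha h}\le C$ there, by (4) and (K1).

#### 2.2.2 An almost maximal point

Let $K$ be a large constant, fixed below, and put $\beta=1/K$. For $L>0$ set
$$
\varphi=\min\{\ell(\cdot,\Omega\setminus G),L\},\qquad\Phi=u\,e^{\alpha h+\beta\varphi}.
$$
The function $\Phi$ is bounded on $G\cap\Omega$, and we may assume that it is not identically zero. Choose $x$ with $\Phi(x)\ge\frac12\sup\Phi$.

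It suffices to prove that $\varphi(x)\le K$. Indeed, this gives $\sup\Phi\le C$, and we then let $L\to\infty$.

Suppose that $\varphi(x)>K$. Then $U=\{z\in\Omega:\ell(x,z)\le K\}$ is contained in $G$. On $U$, the function $f=u/u(x)$ satisfies $f\le6e^{\alpha(h(x)-h)}$.

Choose $t\in\{t_j\}$ with $m\le h_t(x)\le m+1$. The function $h-h_t$ is $\frac1{20t}$-Lipschitz, so $h(x)-h(z)\le m+2-h_t(z)$ in $B(x,3t)\cap\Omega$. Thus
$$
f\le Me^{-\alpha h_t}\qquad\text{in }U\cap B(x,3t). \tag{6}
$$

#### 2.2.3 Reaching a point where $\sigma$ is large

**Claim 2.5.** *There are constants $K_0$ and $c_1\in(0,1)$ with the following property. Let $z\in\Omega$, $\ell(x,z)\le K-K_0$, $r=\sigma(z)<\infty$ and $0<\epsilon<f(z)$. Then there is $z'\in\Omega$ with $|z'-z|\le4r$ and $\ell(z,z')\le K_0$ such that either*

*(i) $\sigma(z')\le r/2$ and $f(z')\ge f(z)-\epsilon$, or*

*(ii) $f(z')\ge f(z)+c_1\epsilon$.*

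*Proof.* Let $O$ be the component of the open set $\{y\in B(z,4r)\cap\Omega:\sigma(y)>r/2\}$ that contains $z$. By Observation 2.3 its $\ell$-diameter is at most a constant $K_0$. So $\overline O\cap\Omega\subset U$.

Suppose that no point of $\overline O\cap\Omega$ satisfies (i). A point of $\partial O\cap B(z,4r)$ either lies in $E$, where $f=0$, or has $\sigma\le r/2$. In both cases $f<f(z)-\epsilon$ there. Hence
$$
v=(f-f(z)+\epsilon)_+\mathbf 1_O
$$
is a subsolution in $B(z,4r)$ vanishing on $E$. Since $\kappa(z,r)\ge\delta'$, Proposition 2.1 gives $\epsilon=v(z)\le(1-c_1)\sup v$. This yields (ii). $\square$

Let
$$
Z=\{z\in B(x,t)\cap\Omega:\ \ell(x,z)\le K/2,\ f(z)\ge\tfrac12\}.
$$

**Claim 2.6.** *There is a constant $N$, independent of $K$, such that if $K\ge2NK_0$, then every point of $Z$ is within $\ell$-distance $NK_0$ of the set*
$$
Y=\{y\in B(x,2t)\cap\Omega:\ \sigma(y)\ge t/(4N)\}.
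$$

*Proof.* Choose an integer $n$ with $Me^{-\alpha n/2}<\frac14$. Put $\epsilon_i=\epsilon_0(3/c_1)^i$, where $\epsilon_0$ is chosen so that $\sum_{i\le n}\epsilon_i\le\frac18$. Let $N$ be an integer larger than $n\big(2M/(c_1\epsilon_0)+1\big)$.

Start at a point of $Z$ and apply Claim 2.5 repeatedly. Use $\epsilon=\epsilon_i$, where $i$ is the number of steps of type (i) made since the last step of type (ii), or since the start. Suppose that $Y$ is not reached in the first $N$ steps. Each step then has Euclidean length less than $t/N$. So all the points lie in $U\cap B(x,2t)$, and (6) applies to them.

Call a string of steps of type (i), followed by one step of type (ii), a *round*. Since $\sum_{k<i}\epsilon_k\le c_1\epsilon_i/2$, each round increases $f$ by at least $c_1\epsilon_0/2$. In particular, each round starts with $f\ge\frac12$.

A round cannot contain $n$ steps of type (i). If it did, let $z_0,\dots,z_n$ be the points visited, and put $r_i=\sigma(z_i)$. Then $r_{i+1}\le r_i/2$ and $|z_n-z_i|\le8r_i$. For $i<n$, choose $j$ with $t_j/2<r_i\le t_j$. Then $z_i\in H_j$, so $\psi_j(z_n)\ge\frac12$. These indices are distinct and have $t_j\le t$. Hence $h_t(z_n)\ge n/2$, and (6) gives $f(z_n)<\frac14$. But $f(z_n)\ge\frac12-\frac18$.

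So every round has at most $n$ steps, and the $N$ steps contain at least $2M/(c_1\epsilon_0)$ complete rounds. After them $f>M$, contrary to (6). $\square$

#### 2.2.4 Conclusion

By Claim 2.6 and Observation 2.3, the values of $\ell(x,\cdot)$ on $Z$ lie in a union of intervals whose total length is bounded independently of $K$. Fix $K\ge2NK_0$ so that $K/2$ exceeds this bound.

Let $O$ be the component of $\{z\in G\cap B(x,t):f>\frac12\}$ that contains $x$. If $\ell(x,\cdot)$ reached the value $K/2$ on $O$, it would take every value in $[0,K/2]$ on $Z$. Hence $\ell(x,\cdot)<K/2$ on $O$.

Since $f\ge\frac12$ on $\overline O$, we have $\overline O\subset\Omega$, and so $\overline O\subset U\subset G$. Consequently $f=\frac12$ on $\partial O\cap B(x,t)$. The function $v=(f-\frac12)\mathbf 1_O$ is then a subsolution in $B(x,t)$ vanishing on $E$. It satisfies $v\le M$ by (6), and $v(x)=\frac12$. This contradicts (5) and proves Proposition 2.4. $\square$

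*Proof of Theorem 1.1(A).* Let $u\le1$ be a subsolution in $B(x,(1+\theta)R)$ vanishing on $E$. Add the set $\{|z-x|\ge3R\}$ to $E$. This does not affect $u$ and does not decrease $D(x,R)$.

By (K3), the first hypothesis of Proposition 2.4 now holds with $G=B(x,R)$ and $R_0=8R$. By (2) in $B(z,\theta R)$ and by (K1),
$$
u(z)\le C\theta^{-C}e^{-c_0W(z,8R)},\qquad z\in G\cap\Omega.
$$
The proposition gives $u(x)\le C\theta^{-C}e^{-\beta\ell(x,\partial B(x,R))}$. Take the geometric mean of this bound and $u(x)\le Ce^{-c_0W(x,R)}$. $\square$

## 3 A subsolution: the proof of Theorem 1.1(B)

### 3.1 The chain

Let $B=B(z,a)$, and let $B'$ be a ball of radius $b$. We call $(B,B')$ an *$\epsilon$-link* if
$$
a\le2b,\qquad B'\subset B(z,5b),\qquad\int_a^{100b}\kappa(z,s)^{\frac1{p-1}}\frac{ds}s\le\epsilon .
$$
We allow $a=0$ when $z\in\Omega$. In that case $B=\{z\}$, and "on a portion of $B$" means "at $z$". By (K1),
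$$
\kappa(z,s)\le C\epsilon^{p-1}\qquad\text{for }a\le s\le50b. \tag{7}
$$
A *chain* is a sequence of balls in which consecutive balls form links.

**Lemma 3.1.** *Let $\epsilon>0$, and let $\delta$ be small in terms of $\epsilon$. Let $r_*>0$, and let $\gamma$ be a curve of length $L$ from $x\in\Omega$ to a point $y$, with $\int_\gamma ds/\rho<\infty$. Then there is a chain of at most*
$$
C(\epsilon)\Big(1+W(x,r_*)+\int_\gamma\frac{ds}\rho+\frac L{r_*}\Big)
$$
*$\epsilon$-links from $\{x\}$ to a ball centred at $y$, with all radii at most $r_*$. If $\rho(y)\ge1000r_*$, the last ball can be taken to be $B(y,r_*)$.*

*Proof.* Parametrize $\gamma$ by arclength, and put $\tilde\rho(s)=\min\{\rho(\gamma(s)),1000r_*\}$. We construct balls $B_k=B(\gamma(s_k),r_k)$ with $\tilde\rho(s_k)\ge1000r_k$.

Start with $s_0=0$ and $r_0=2^{-n}r_*$. Here $n$ is so large that this condition holds and $(\{x\},B_0)$ is an $\epsilon$-link. Stop when $s_k+2r_k>L$. Otherwise let $I_k=[s_k+r_k,s_k+2r_k]$ and make one of two steps.

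- *Up.* If some $s\in I_k$ has $\tilde\rho(s)\ge2000r_k$, take $(s_{k+1},r_{k+1})=(s,2r_k)$.
- *Down.* Otherwise take $(s_{k+1},r_{k+1})=(s_k,r_k/2)$.

Each pair $(B_k,B_{k+1})$ is an $\epsilon$-link, provided $\delta^{1/(p-1)}\log200\le\epsilon$.

Between two down steps from the same radius $r$, the parameter advances by at least $r/2$. So the intervals $I_k$ of the down steps from radius $r$ overlap at most three times. On them $r>\tilde\rho/2000$. Summing over dyadic $r$, the number $N_\downarrow$ of down steps satisfies
$$
N_\downarrow=\sum_{\text{down}}\int_{I_k}\frac{ds}{r_k}\le C\int_0^L\frac{ds}{\tilde\rho}\le C\Big(\int_\gamma\frac{ds}\rho+\frac L{r_*}\Big).
$$
Since $r_k\le r_*$, the process stops. We then add one link, to $B(y,r_k)$.

Put $q_k=s_k/r_k$, and call an up step *central* if $q_k<4$. An up step gives $q_{k+1}\le q_k/2+1$. So the quantity $\max(q_k,3)$ does not increase in a central step, and it is multiplied by at most $\frac34$ in any other up step. In a down step it at most doubles. Hence there are at most $3N_\downarrow$ non-central up steps, and at most $4N_\downarrow+1$ maximal runs of central steps.

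Let $B_i,\dots,B_j$ be such a run. For $r_i\le s\le100r_j$, choose $k\in[i,j]$ with $r_k\le s\le100r_k$. Then $B(x,s)\subset B(\gamma(s_k),5s)$, so $\kappa(x,s)\le C\delta$. Replace the run by
$$
B_i,\ B(x,a_0),\ \dots,\ B(x,a_l),\ B_j,\qquad r_i=a_0<\dots<a_l=r_j,
$$
where $W(x,a_{k+1})-W(x,a_k)\le\epsilon/2$ and $l\le1+\frac2\epsilon\big(W(x,r_j)-W(x,r_i)\big)$. For small $\delta$, consecutive balls again form $\epsilon$-links.

There are at most four central steps from any given radius $r$, since each advances the parameter by at least $r$. So the differences $W(x,r_j)-W(x,r_i)$ add up to at most $4W(x,r_*)$. This proves the bound on the number of links.

If $\rho(y)\ge1000r_*$, prolong $\gamma$ by letting it rest at $y$ for parameter length $10r_*$. The argument only used that $\gamma$ is $1$-Lipschitz. On the added piece the radius doubles until it equals $r_*$, and then alternates between $r_*/2$ and $r_*$. The last link can therefore go to $B(y,r_*)$. $\square$

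Let $E_n$ be the union of the closed dyadic cubes of side $2^{-n}$ that meet $E$. These sets are neighbourhoods of $E$. By the definition of admissibility, their functions $\kappa$ decrease pointwise to that of $E$. By monotone convergence, a finite chain of $\frac\epsilon2$-links for $E$ is a chain of $\epsilon$-links for $E_n$ when $n$ is large.

### 3.2 Crossing a link

In this subsection $E$ is a union of closed cubes of one dyadic grid, so all boundary points are regular. Fix a link $(B,B')$, rescale so that $b=1$, and put
$$
\hat B=B(z,20),\qquad J(g)=\int_{\hat B}\big(|\nabla g|^p+Vg^p\big).
$$
The constants here do not depend on $\delta$.

We use the following theorem of Kilpeläinen and Malý [KM, Theorem 1.6]. If $w\ge0$ is $\mathcal A$-superharmonic in $B(y,3r)$ and $\mu=-\operatorname{div}\mathcal A(x,\nabla w)$, then
$$
w(y)\le C\inf_{B(y,r)}w+C\int_0^{2r}\Big(\frac{\mu(B(y,s))}{s^{d-p}}\Big)^{\frac1{p-1}}\frac{ds}s. \tag{8}
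$$

**Claim 3.2.** *For every $\eta>0$ there is $\epsilon_1>0$ with the following property. Let $(B,B')$ be an $\epsilon_1$-link. Let $g_0\in W^{1,p}(\hat B)$ take values in $[0,1]$, vanish near $E$, and satisfy $J(g_0)+\|1-g_0\|_p^p\le\epsilon_1$. Then the solution $g$ of (1) in $\hat B\setminus E$ with boundary values $g_0$ is at least $1-\eta$ on a portion $1-\eta$ of $B$.*

*Proof.* Extend $g$ by zero to $E$, and put $w=1-g$. Testing the equation with $g-g_0$ gives $J(g)\le CJ(g_0)$. Friedrichs' inequality for $g-g_0$ then gives $\|w\|_p^p\le C\epsilon_1$.

Since $g$ is a subsolution in $\hat B$, the distribution $\mu=-\operatorname{div}\mathcal A(x,\nabla w)$ is a non-negative measure. Off $E$ it equals $Vg^{p-1}dx$.

Let $s\le10$, and let $\phi$ be admissible for $(z,s)$. From $\int g\phi^p\,d\mu\ge0$ we get $\int\phi^p|\nabla w|^p\le C\int|\nabla\phi|^p$. By Hölder's inequality, $\int\phi^p\,d\mu\le C\int|\nabla\phi|^p$. Moreover,
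$$
\int_{B(z,s)}(1-\phi^p)\,d\mu\le p\int_{B(z,s)}(1-\phi)Vg^{p-1}\le C\int_{B(z,s)}V(1-\phi)^p+\tfrac12\mu(B(z,s)),
$$
by Young's inequality and $g^p\le g^{p-1}$. Adding these bounds,
$$
\mu(B(z,s))\le C\kappa(z,s)s^{d-p},\qquad s\le10. \tag{9}
$$

Apply (8) with $r=2$ at a point $y\in B$. The infimum is at most $C\epsilon_1^{1/p}$. For $s\ge a$ we have $B(y,s)\subset B(z,2s)$, so by (9) this range contributes at most $C\epsilon_1$.

It remains to treat $s<a$. By the weak type bound for the maximal function, together with (7) and (9), on a portion $1-\eta$ of $B$ we have
$$
\mu(B(y,s))\le C\eta^{-1}\epsilon_1^{p-1}a^{-p}s^d\qquad\text{for all }s<a.
$$
At those points this range contributes at most $C\eta^{-1/(p-1)}\epsilon_1$. $\square$

**Lemma 3.3.** *There are $\epsilon,c>0$ such that the following holds for every $\epsilon$-link $(B,B')$. Let $u\ge0$ be continuous, locally in $W^{1,p}(\mathbb R^d)$, and a supersolution off $E$. If $u\ge m$ on a quarter of $B'$, then $u\ge cm$ on a quarter of $B$.*

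*Proof.* We may assume that $m=1$ and, after adding a small constant, that $u>0$. By (7), there is $\phi$ admissible for $(z,40)$ with energy at most $C\epsilon^{p-1}$.

Let $\xi$ be the product of $1-\phi$ and a cutoff that equals $1$ on $\hat B$ and is supported in $B(z,40)$. Testing with $\xi^pu^{1-p}$ gives
$$
\int\xi^p|\nabla\log u|^p\le C\int\big(|\nabla\xi|^p+V\xi^p\big)\le C.
$$
For a large $M$, put
$$
g_0=(1-\phi)\Big(1-\frac1M\log^+\frac1u\Big)_+ .
$$
Then $g_0\le e^Mu$ and $J(g_0)\le C(M^{-p}+\epsilon^{p-1})$. The function $1-\phi-g_0$ vanishes on a quarter of $B'$. By Poincaré's inequality, $\|1-g_0\|_p^p$ obeys the same bound as $J(g_0)$.

For large $M$ and small $\epsilon$, Claim 3.2 applies with $\eta=\frac12$. The comparison principle gives $u\ge e^{-M}g$, so $u\ge e^{-M}/2$ on half of $B$. $\square$

### 3.3 The function

Let $\gamma$ go from $x$ to $\partial B(x,R)$, with $I=\int_\gamma ds/\rho<\infty$, and put $r_*=2R$.

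If $\rho<1000r_*$ along $\gamma$, then its length is at most $1000r_*I$. Otherwise, cut $\gamma$ at a point where $\rho\ge1000r_*$, chosen within arclength $r_*$ of the infimum of such points. The remaining curve has length at most $1000r_*I+r_*$.

Let $\epsilon$ be as in Lemma 3.3. In both cases, Lemma 3.1 gives a chain of $N\le C(1+W(x,R)+I)$ links, which are $\epsilon$-links for some $E_n$. The last ball is either centred on the sphere or has radius $2R$. So at least half of it lies outside $\overline{B(x,R)}$.

Choose $k$ so large that $E_k\cap\overline{B(x,R)}$ lies in the interior of $E_n$. Choose a smooth $\chi$ with values in $[0,1]$ that vanishes on $E_k\cap\overline{B(x,R)}$, and equals $1$ off $E_n$ and on a quarter of the last ball.

Let $u$ solve (1) in $B(x,R)\setminus E_k$ with boundary values $\chi$, and put $u=\chi$ elsewhere. Then $u$ is continuous and $0\le u\le1$. It is a subsolution in $B(x,R)$ that vanishes on $E$ there, and it is a supersolution off $E_n$.

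Apply Lemma 3.3 along the chain, from the last ball back to $x$. This gives $\omega(x,R)\ge u(x)\ge c^N$, which proves Theorem 1.1(B). $\square$

## 4 The heat kernel: the proof of Theorem 1.2

Let $X$ be the diffusion generated by $\operatorname{div}A\nabla$. Kill it on $E$ and at rate $V$, and let $\zeta$ be its lifetime. Then $k_t$ is the transition density of the killed process. Write $\tau_B$ for the exit time of $X$ from $B$.

We use two classical estimates for the process without killing [Ar, FS].

- Its kernel is at most $Ct^{-d/2}$. Consequently $P_z(\tau_{B(z,r)}>t)\le Ce^{-ct/r^2}$.
- Its Dirichlet kernel in $B(z,20b)$ is at least $2c_2b^{-d}$ on $B(z,5b)\times B(z,5b)$, for $b^2\le t\le2b^2$.

The function $P_z(\tau_B<\zeta)$ is the increasing limit of the subsolutions obtained by replacing $E$ with $E_n$. So Proposition 2.1 applies to it.

### 4.1 The upper bound

For $q\ge1$, a path alive at time $r^2$ has either left $B(z,r/q)$ alive or stayed inside it. By (2) and (K1),
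$$
P_z(\zeta>r^2)\le Cq^Ce^{-c_0W(z,r)}+Ce^{-cq^2}.
$$
Taking $q^2=1+W(z,r)$ gives
$$
P_z(\zeta>r^2)\le Ce^{-cW(z,r)}. \tag{10}
$$
By the semigroup property,
$$
k_t(x,y)\le Ct^{-d/2}P_x(\zeta>t/2). \tag{11}
$$
These two bounds and symmetry account for the Wiener terms. By taking a geometric mean, it remains to prove $k_t(x,y)\le Ct^{-d/2}e^{-cS}$ for every finite $S$ with $1\le S\le S(t,x,y)$.

Put $\nu=\sqrt{S/t}$, and let $\ell_\nu$ be the distance with density $\max(1/\rho,\nu)$. Define the open set
$$
U_x=\{z\in\Omega:\ell_\nu(x,z)<S/20\},
$$
and define $U_y$ in the same way.

**Claim 4.1.** $\displaystyle\int_0^tP_x(X_s\notin U_x,\ s<\zeta)\,ds\le Cte^{-cS}$.

*Proof.* Let $\lambda=\epsilon^2\nu^2$ with $0<\epsilon<1$, and put
$$
u(z)=\lambda\int_0^\infty e^{-\lambda s}P_z(X_s\notin U_x,\ s<\zeta_n)\,ds,
$$
where $\zeta_n$ is the lifetime with $E$ replaced by $E_n$. This function is continuous and vanishes on $E$. In $U_x$ it is a subsolution for the potential $V+\lambda$. By (10) and (K1), $u(z)\le Ce^{-aW(z,\lambda^{-1/2})}$ for a small constant $a>0$.

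Replacing $V$ by $V+\lambda$ increases $\kappa(z,r)$ by at most $C\lambda r^2$. So it increases $W(z,\lambda^{-1/2})$ by at most $C$. By (K3), the new $\kappa$ is at least $\delta$ for $r\ge\lambda^{-1/2}$. The new capacitary radius is therefore at most $\min(\rho,\lambda^{-1/2})$, and the new distance is at least $\epsilon\ell_\nu$.

Proposition 2.4 now gives $u(x)\le Ce^{-\beta\epsilon S/20}$, with $C$ and $\beta$ independent of $\epsilon$. Letting $n\to\infty$, we bound the integral in the claim by $C\lambda^{-1}e^{\epsilon^2S-\beta\epsilon S/20}$. Take $\epsilon=\beta/40$. $\square$

**The case $U_x\cap U_y=\emptyset$.** Write
$$
k_t(x,y)=\frac3t\int_{t/3}^{2t/3}\!\!\int k_s(x,z)k_{t-s}(z,y)\,dz\,ds .
$$
For $z\notin U_x$, bound the second factor by $Ct^{-d/2}$ and use the claim. For $z\notin U_y$, exchange the roles of $x$ and $y$. This gives the required bound.

**The case $U_x\cap U_y\ne\emptyset$.** For each $z\in U_x$ there is a curve from $x$ through $z$ to $y$ of $\ell_\nu$-length less than $S/5$. Traversed with speed $\max(1/\rho,\nu)$, it takes time at most $t/5$ and has action at most $2S/5$. If $\rho(z)>2/\nu$, resting at $z$ for the remaining time adds at most $S/4$. That contradicts $S\le S(t,x,y)$. Hence
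$$
U_x\subset F:=\{z\in\Omega:\rho(z)\le2/\nu\}.
$$

Starting from $z\in F$, the process is killed before leaving $B(z,4\rho(z))$ with probability at least $c$, by Proposition 2.1. So it is killed within time $T=C\nu^{-2}$ with probability at least $c/2$.

A path that spends time at least $t/4$ in $F$ before time $t/2$ visits $F$ at least $t/(4T)-1$ times, at moments separated by $T$. By the strong Markov property, it does so and survives with probability at most $Ce^{-cS}$. Every other path alive at time $t/2$ spends time at least $t/4$ outside $U_x$. By Claim 4.1, this also has probability at most $Ce^{-cS}$.

Thus $P_x(\zeta>t/2)\le Ce^{-cS}$, and (11) finishes the proof. $\square$

### 4.2 The lower bound

**Claim 4.2.** *Let $E$ be as in Section 3.2, and let $(B,B')$ be an $\epsilon$-link with $\epsilon$ small. If $b^2\le T\le2b^2$, then $k_T\ge c_2b^{-d}$ on a portion $\frac{15}{16}$ of $B\times B'$.*

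*Proof.* Apply Claim 3.2 to $g_0=1-\phi$, with $\phi$ as in Lemma 3.3. Since $g(w)\le P_w(\tau_{\hat B}<\zeta)$, we get $P_w(\zeta\le\tau_{\hat B})\le\eta$ on a portion $1-\eta$ of $B$.

For such $w$, killing removes total mass at most $\eta$ from the Dirichlet kernel of $\hat B$. So $k_T(w,\cdot)<c_2b^{-d}$ on a portion at most $C\eta$ of $B'$. Take $\eta$ small. $\square$

Suppose that $k_s(x,\cdot)\ge ma^{-d}$ on three quarters of $B$. For three quarters of the points $w'\in B'$, the bound of the claim holds at $(w,w')$ for three quarters of the points $w\in B$. By the semigroup property,
$$
k_{s+T}(x,\cdot)\ge cmb^{-d}\quad\text{on three quarters of }B'. \tag{12}
$$
For the first link, which starts at $\{x\}$, the claim gives (12) directly with $s=0$ and $m=1$.

Assume that $Q<\infty$, put $Q_1=Q+1$, and take a curve from $x$ to $y$ with action less than $Q_1$. Its length is at most $\sqrt{Q_1t}$, and $\int ds/\rho\le Q_1$ along it. It contains a point $z$ with $\rho(z)\ge\sqrt{t/Q_1}$.

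Let $r_*=\tau\sqrt{t/Q_1}$, with $\tau\le10^{-3}$. Lemma 3.1 gives chains from $\{x\}$ and from $\{y\}$ to $B(z,r_*)$, each with at most $CQ_1/\tau$ links. We replace $E$ by a suitable $E_n$, which only decreases $k$.

Spending time $b^2$ on each link, a chain takes total time at most $C\tau t$. Fix $\tau$ so that this is at most $t/4$. Fill the remaining time up to $t/2$ with at most $Q_1/\tau^2$ links from $B(z,r_*)$ to itself.

By (12), each of $k_{t/2}(x,\cdot)$ and $k_{t/2}(y,\cdot)$ is at least $e^{-CQ_1}r_*^{-d}$ on three quarters of $B(z,r_*)$. Integrating their product gives $k_t(x,y)\ge ce^{-2CQ_1}r_*^{-d}$. Since $r_*\le\sqrt t$, the theorem follows. $\square$

## 5 The corollaries

### 5.1 Green's function

We have $S(t,x,y)\ge\ell(x,y)+R^2/(2t)$ and $W(x,\sqrt t)\ge W(x,R)-C\log^+(R/\sqrt t)$. Integrating the upper bound of Theorem 1.2 gives the upper bound of Corollary 1.3.

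For the lower bound, we decrease $\delta_0$ and regard the given threshold as $\delta'$. The distance in the statement is then defined by $\sigma$. Assume that $Q<\infty$, and take a curve $\gamma$ from $x$ to $y$ with $\int_\gamma ds/\sigma\le Q+1$.

Let $R'=2^kR$ with $k\ge0$. If $\gamma$ leaves $\overline{B(x,2R')}$, it crosses the annulus $\{R'<|z-x|<2R'\}$ before its first exit and again after its last return. Call $k$ *bad* if this happens and $\sigma<400R'$ along one of these two crossings. The annuli are disjoint, and each bad $k$ contributes at least $1/400$ to the integral. So we can fix $k\le400(Q+1)$ that is not bad.

Let $Y=\{z\in\overline{B(x,2R')}:\sigma(z)\ge400R'\}$. Before its first visit to $Y$ and after its last one, $\gamma$ stays in $\overline{B(x,2R')}$, and so has $\sigma<400R'$. If $\gamma$ misses $Y$, this holds along the whole curve. If it meets $Y$, choose visits within arclength $R'$ of the infimum and the supremum of the visiting times. Replace the arc between them by the curve of Lemma 2.2.

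With $\tilde\rho=\min(\rho,400R')$, the resulting curve has $\int ds/\tilde\rho\le Q':=C(Q+1)$. Let $b$ be the supremum of $\tilde\rho$ on it, and put $T=Q'b^2$. Travel with speed $1/\tilde\rho$, which takes time at most $T$, and rest at a point where $\tilde\rho\ge b/2$. This shows that $S(t,x,y)\le10Q'$ for $T\le t\le2T$.

Since $T\le R^2e^{C(Q+1)}$, (K1) bounds both Wiener terms at these times by $C(Q+1)$. Integrating the lower bound of Theorem 1.2 over $[T,2T]$ completes the proof. $\square$

### 5.2 Hölder regularity

The function $H$ is the limit of the solutions $H_n$ with boundary values $|z|$ on a regular exhaustion of $\Omega$. Extend $H_n$ by $|z|$. For $|x|\le s$, the function $(H_n-3s)_+$ is a subsolution in $B(x,2s)$ vanishing on $E$. By Theorem 1.1(A),
$$
H(x)\le3s+C\operatorname{diam}(\Omega)\,e^{-cD(x,s)} .
$$
Taking $s=|x|^\epsilon$ proves that the condition is sufficient.

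For necessity, let $v$ solve (1) in $\{s/4<|z|<2\operatorname{diam}\Omega\}$, with values $0$ on the inner sphere and $s/4$ on the outer one. Extended by zero to the inner ball, it is a subsolution with $v\le|z|$. Hence $v\le H$ in $\Omega$.

A Harnack chain gives $v\ge s^N$ on $\Omega\cap\{|z|\ge s/2\}$ for all small $s$, with $N$ independent of $s$. For $|x|\le s/4$, the comparison principle and Theorem 1.1(B) then give
$$
H(x)\ge s^N\omega(x,s)\ge cs^Ne^{-CD(x,s)}.
$$
If $H(x)=O(|x|^\alpha)$, take $s=|x|^\epsilon$ with $\epsilon$ small. This yields the condition of Corollary 1.4.

Finally, given two operators, choose one $\delta$ that is small enough for both. The condition is then the same for both of them. $\square$

## 6 Appendix: the proof of Proposition 2.1

We follow [GZ]. Let $r=1$, and write $B_s=B(z,s)$. Replacing $v$ by $(v-t)_+$ with small $t>0$, we may assume that $v$ vanishes near $E$ and that $w=1-v\ge t$.

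The function $w$ is a supersolution of the equation without potential. Put $b=\inf_{B_1}w$. The weak Harnack inequality [HKM, Chapter 3] gives $\int_{B_3}w^q\le Cb^q$ for $0<q\le q_0$, with some $q_0>p-1$.

For small $\tau>0$, testing with $w^{-\tau}$ times a cutoff gives
$$
\int_{B_2}|\nabla w|^pw^{-1-\tau}\le C\int_{B_3}w^{p-1-\tau}.
$$
By Hölder's inequality,
$$
\int_{B_2}|\nabla w|^{p-1}\le\Big(\int_{B_2}|\nabla w|^pw^{-1-\tau}\Big)^{\frac{p-1}p}\Big(\int_{B_2}w^{(1+\tau)(p-1)}\Big)^{\frac1p}\le Cb^{p-1}.
$$
Let $\xi$ be a cutoff supported in $B_2$ and equal to $1$ near $\overline{B_1}$. Testing the inequality for $v$ with $v\xi^p$ gives
$$
\int\xi^p\big(|\nabla v|^p+Vv^p\big)\le Cb^{p-1}.
$$
The function $\xi w$ is admissible, and $w^p\le w^{p-1}$. Hence $\kappa(z,1)\le Cb^{p-1}$, which is the first assertion.

To obtain (2), apply this assertion with the radii $4^{-k}s$ for $k\ge1$, where $r/4\le s\le r$. Take logarithms, add, and average with respect to $ds/s$. $\square$
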